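\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{Def}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\Ts}{\operatorname{Ts}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Core}{\operatorname{Core}}

\begin{document}
\title{Treewidth Determines the Resolution Complexity of Tseitin Formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Tseitin formulas encode a parity contradiction on a graph. On graphs of bounded
degree, dynamic programming refutes them in size exponential in the treewidth.
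This is known to be optimal for regular resolution, but for unrestricted
resolution matching bounds were available only for special graphs, such as
expanders and grids. We close this gap in two steps. First, we give a substitute
for the grid-minor theorem that loses only a constant factor: every subcubic
graph has a topological minor that retains a constant fraction of its treewidth
even after a small constant fraction of the edges is deleted at random. Second,
we use this minor to prove that every resolution refutation of a Tseitin formula
on a connected graph $G$ has size $2^{\Omega(\tw(G))}$. On Tseitin formulas,
regular resolution therefore polynomially simulates unrestricted resolution,
which is the polynomial form of a conjecture of Urquhart. The lower bound
extends to polynomial calculus, Sherali--Adams and sum-of-squares.
\end{abstract}

\section{Introduction}

A Tseitin formula asserts that a graph has a subgraph with an odd number of
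vertices of odd degree. These contradictions were introduced in \cite{tseitin},
and they have served ever since as a test case for lower bounds on the length of
proofs. We recall the two definitions involved.

\begin{Def}
Let $G=(V,E)$ be a connected graph with at least one edge, and let
$\sigma:V\to\F_2$ satisfy $\sum_v\sigma(v)=1$. The \emph{Tseitin formula}
$\Ts(G,\sigma)$ has a variable $x_e$ for each edge. For each vertex $v$ it
contains the $2^{\deg(v)-1}$ clauses on the variables $\{x_e: e\ni v\}$ that
express
\[ \sum_{e\ni v}x_e=\sigma(v) \pmod 2 . \]
We call these clauses the \emph{axioms at $v$}.
\end{Def}

\begin{Def}
A \emph{resolution refutation} is a sequence of clauses that ends with the empty
clause, and in which each clause is an axiom or has the form $A\vee B$ for two
earlier clauses $A\vee x$ and $B\vee\neg x$. Its \emph{size} is the number of
clauses. It is \emph{regular} if no variable is resolved twice along a path of
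the derivation. We write $\Res(G,\sigma)$ for the least size of a refutation of
$\Ts(G,\sigma)$.
\end{Def}

Two variables of $\Ts(G,\sigma)$ share a clause exactly when their edges share a
vertex. The intersection graph of the formula is thus the line graph $L(G)$, and
variable elimination gives a regular refutation of size
$|E|\,2^{O(\tw(L(G)))}$ \cite{rishdechter,AR}. The same parameter governs the
least width of a refutation \cite{AR,GTT}. For graphs of bounded degree it is
within a constant factor of $\tw(G)$.

Regularity can cost an exponential factor on other formulas \cite{AJPU}.
Urquhart \cite{urquhart}, who proved the exponential lower bound for expanders,
conjectured that irregular steps do not help on Tseitin formulas. The regular
case is now well understood. Itsykson, Riazanov, Sagunov and Smirnov \cite{IRSS}
proved the lower bound $2^{\Omega(\tw(G)/\log|V|)}$, de Colnet and Mengel
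\cite{dCM} removed the logarithm for bounded degree, and Itsykson, Riazanov and
Smirnov \cite{IRS} reached $2^{\Omega(\tw(G))}$ for all connected graphs. These
proofs convert a regular refutation into a read-once program or a decomposable
circuit, and they do not apply to unrestricted refutations.

A general method for proving hardness on \emph{every} graph of large treewidth
was used by Chandrasekaran, Srebro and Harsha \cite{CSH} for inference, and was
developed by Faenza, Mu\~noz and Pokutta \cite{FMP} for optimization and
extension complexity. One finds a grid minor, places a hard instance on it,
copies each variable along the contracted edges, and makes all remaining edges
irrelevant. The method loses a polynomial factor in the exponent, since the
largest grid minor may be much smaller than the treewidth. We follow the scheme
of \cite{FMP}, but we replace the grid by a minor that depends on the graph and
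that incurs no such loss.

\subsection*{Contribution}

We answer two questions. The first is about graphs, and its answer is the tool
for the second.

\begin{enumerate}
\item One reason why grids are hard for resolution is their redundancy: a
constant fraction of the rows and columns can be discarded at random, and a
large grid remains. So we ask:
\begin{center}
\emph{Does large treewidth always contain a redundant structure of comparable
treewidth?}
\end{center}
For subcubic graphs the answer is yes (Main Theorem \ref{main:minor}), and the
structure is easy to describe. It suffices to take a minimal subgraph in which a
given set of terminals stays well-linked. We show that minimality forces an
isoperimetric inequality, and that this inequality limits the number of cuts
enough for a union bound.

\item The results on regular resolution leave the following question open:
\begin{center}
\emph{Is there a family of graphs on which unrestricted resolution beats
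treewidth?}
\end{center}
We prove that there is none: $\Res(G,\sigma)\ge 2^{\Omega(\tw(G))}$ for every
connected graph (Main Theorem \ref{main:res}). We also determine the complexity
up to a polynomial when the degrees are unbounded. It follows that regular
resolution polynomially simulates resolution on all Tseitin formulas, and that
resolution is automatable on them (Corollary \ref{cor:sim}). In contrast,
automating resolution on general formulas is NP-hard \cite{AM}.
\end{enumerate}

The results are unconditional. The constants we obtain are very small, and we
have not optimized them. We do not address the literal form of Urquhart's
conjecture, in which a shortest refutation is required to be regular.

\subsection*{Outline}

Section \ref{sec:notation} fixes notation. Section \ref{sec:minor} constructs
the minor, and Section \ref{sec:res} proves the resolution lower bound. Each of
these two sections states its main theorem, reviews the earlier work and the
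tools that it needs, and then gives the proof. Section \ref{sec:related} treats
algebraic and semidefinite proof systems.

\section{Notation}\label{sec:notation}

Graphs are finite and loopless, and they may have parallel edges. A graph is
\emph{subcubic} if all degrees are at most $3$. We write $\Delta(G)$ for the
maximum degree and $\tw(G)$ for the treewidth. For a vertex set $U$, the cut
$\delta(U)$ consists of the edges with exactly one end in $U$, and
$d(U)=|\delta(U)|$. The function $d$ is submodular:
\[ d(U\cap Z)+d(U\cup Z)\le d(U)+d(Z). \]
We identify sets of edges or vertices with their indicator vectors over $\F_2$.
For an edge set $y$, we write $\partial y$ for the set of vertices that meet an
odd number of its edges. In a connected graph, every vertex set of even size has
this form.

A \emph{monomial} is a product of literals $x_e$ and $\bar x_e=1-x_e$. For a
clause $C$, we let $m_C$ be the monomial that equals $1$ exactly when $C$ is
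false.

\section{A minor that survives random deletions}\label{sec:minor}

It is convenient to measure treewidth by the connectivity between marked leaves.
Section \ref{sec:networks} explains how to pass from a graph to this setting.

\begin{Def}
A \emph{network} is a subcubic graph with a set $T$ of $k\ge12$ vertices of
degree one, called \emph{terminals}. The other vertices are \emph{inner}, and an
edge is \emph{inner} if both its ends are. The network is \emph{well-linked} if
every vertex set $U$ satisfies
\begin{equation}\label{eq:wl}
d(U)\ \ge\ \min\{|U\cap T|,\ |T\setminus U|\}.
\end{equation}
\end{Def}

Throughout the paper we fix $p=e^{-104}$.

\begin{maintheorem}\label{main:minor}
Every well-linked network with $k$ terminals contains a subdivision of a
connected network $\Gamma$, with the same terminals, that has the following
properties.
\begin{enumerate}[(a)]
\item Let $D$ contain each inner edge of $\Gamma$ independently with probability
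$p$. With probability at least $1-(2/e)^k$, for every set $S$ of fewer than
$k/6$ inner edges, some component of $\Gamma-D-S$ contains more than $2k/3$
terminals.
\item Every set $S$ of inner edges has a subset $I$ with $|I|\ge|S|/9$ such that
$\Gamma-I$ is connected.
\end{enumerate}
\end{maintheorem}

\begin{remark}
Suppressing vertices of degree two would not be enough. If the edges of a
network are replaced by very long ladders, then random deletions sever almost
all of them. The theorem has to discard such thin parts at every scale.
\end{remark}

\subsection{Related work and graph-theoretic tools}

Chekuri and Chuzhoy \cite{CCsparse} showed that a graph of treewidth $k$ has a
subcubic topological minor of size polynomial in $k$ and treewidth
$k/\operatorname{polylog}k$. Their proof bounds the size of a minimal graph
containing two given linkages. We must preserve all linkages at once in order to
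avoid the polylogarithmic loss. For this we adapt the linear-algebraic method of
Kratsch and Wahlstr\"om \cite{KW}, which rests on the representability of
gammoids.

\begin{theorem}[Mason \cite{mason}, Lindstr\"om \cite{lindstrom}]\label{thm:gammoid}
Consider a digraph with $b$ nodes designated as sources. One can assign a vector
in $\R^b$ to each node so that, for every node set $Y$, the rank of the vectors
of $Y$ is the maximum number of node-disjoint directed paths from the sources
to $Y$.
\end{theorem}

We also count cuts through the probability that they survive random
contractions. This idea is due to Karger and Stein \cite{KS}; we contract in
parallel rounds, as in Bor\r{u}vka's algorithm. Exponential bounds on the number
of cuts are the input to the Peierls argument in percolation theory. For their
relation to isoperimetry, see Benjamini and Schramm \cite{BS} and Easo, Severo
and Tassion \cite{EST}. Lemma \ref{lem:count} is a finite statement of this
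kind. We prove it in full, but we do not claim that its method is new.

\subsection{Proof of Main Theorem \ref{main:minor}}

We let $\Gamma$ be a minimal well-linked network. We first show that a set of
inner vertices with a small boundary is small. We deduce that $\Gamma$ has few
cuts of any given size, and then take a union bound over these cuts.

\subsubsection{Critical networks}

In a well-linked network, call $U$ \emph{tight} if \eqref{eq:wl} holds with
equality. The complement of a tight set is tight. Moreover,
\begin{equation}\label{eq:tight}
U \text{ tight and } U'\cap T=U\cap T \quad\Longrightarrow\quad d(U')\ge d(U).
\end{equation}

\begin{Def}
A well-linked network is \emph{critical} if it is connected, all its inner
vertices have degree $3$, and every edge lies in $\delta(U)$ for some tight
set~$U$.
\end{Def}

\begin{lemma}\label{lem:critical}
Every well-linked network $N$ contains a subdivision of a critical network with
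the same terminals.
\end{lemma}

\begin{proof}
Consider the well-linked networks that have terminal set $T$, no isolated
vertices, and a subdivision contained in $N$. Let $\Gamma$ be one with the
fewest edges. An edge in no tight cut could be deleted without violating
\eqref{eq:wl}, so there is no such edge.

By \eqref{eq:wl}, all terminals lie in one component. Any other component $K$
would contain an edge of a tight cut $\delta(U)$, and $U\setminus K$ would
contradict \eqref{eq:tight}. Hence $\Gamma$ is connected.

Suppose that all edges at an inner vertex $v$ go to a single neighbor, and take
a tight cut containing them. Moving $v$ to the side of this neighbor contradicts
\eqref{eq:tight}. Finally, an inner vertex of degree $2$ with distinct neighbors
could be suppressed, which preserves \eqref{eq:wl}. So every inner vertex has
degree $3$.
\end{proof}

For the rest of this section, $\Gamma$ is a critical network.

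\subsubsection{An isoperimetric inequality}

\begin{lemma}\label{lem:iso}
Every nonempty set $R$ of inner vertices satisfies $d(R)\ge3$ and
$|R|\le d(R)^8$.
\end{lemma}

\begin{proof}
Suppose first that $d(R)\le2$. Fix, if there is one, a path $P$ that enters $R$
through one edge of $\delta(R)$ and leaves through the other. Vertices of $R$
have degree $3$, so some edge $e$ with an end in $R$ is not on $P$. Let $U$ be
tight with $e\in\delta(U)$. By \eqref{eq:tight} and Menger's theorem, there are
$d(U)$ edge-disjoint paths from $U\cap T$ to $T\setminus U$, and every such
system uses all of $\delta(U)$. At most one of the paths meets $R$, and we can
reroute it along $P$. The resulting system avoids $e$, a contradiction.

Now put $b=d(R)$. For $Q\subseteq R$ define
\[ r(Q)=\min\{d(Z): Q\subseteq Z\subseteq R\}. \]
This is also the maximum number of edge-disjoint paths from $Q$ to the
complement of $R$. We claim that there are subspaces $A_v\subseteq\R^b$, for
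$v\in R$, with
\begin{equation}\label{eq:rep}
\dim\sum_{v\in Q}A_v=r(Q)\qquad\text{for all }Q\subseteq R.
\end{equation}
To see this, form a digraph with a node for each edge that has an end in $R$,
and three further nodes $v^1,v^2,v^3$ for each $v\in R$. Add an arc $e\to e'$
whenever $e$ and $e'$ share an end in $R$, and an arc $e\to v^i$ whenever $v$ is
an end of $e$. The sources are the $b$ edges of $\delta(R)$. A system of $r(Q)$
edge-disjoint paths gives $r(Q)$ node-disjoint paths from the sources to
$\{v^i: v\in Q\}$. There cannot be more, because each such directed path meets
$\delta(Z)$ whenever $Q\subseteq Z\subseteq R$. So \eqref{eq:rep} follows from
Theorem \ref{thm:gammoid}, with $A_v$ spanned by the vectors of $v^1,v^2,v^3$.

Fix $v\in R$, with edges $e_1,e_2,e_3$, and choose tight sets $U_i$ with
$e_i\in\delta(U_i)$. These three sets divide $R\setminus\{v\}$ into eight cells,
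some of which may be empty. The main step is to show that
\begin{equation}\label{eq:jump}
r(Q\cup\{v\})>r(Q)\qquad\text{for each cell }Q.
\end{equation}
Suppose not. Then some $Z$ with $Q\cup\{v\}\subseteq Z\subseteq R$ has
$d(Z)=r(Q)$. After complementing some of the $U_i$, we may assume that
$Q\subseteq U_i$ for all $i$. Since $Z$ contains no terminal, \eqref{eq:tight}
gives $d(Z\cup U_i)\ge d(U_i)$. Submodularity then gives
$d(Z\cap U_i)\le d(Z)=r(Q)$.

Take $r(Q)$ edge-disjoint paths from $Q$ to the complement of $R$. Together they
use every edge of $\delta(Z)$ and every edge of each $\delta(Z\cap U_i)$. If the
other end of $e_i$ lies outside $Z$, then $e_i\in\delta(Z)$. If it lies in $Z$,
then $e_i\in\delta(Z\cap U_i)$. Thus the paths use all three edges at $v$. But
no path starts or ends at $v$, so they use an even number of these edges. This
proves \eqref{eq:jump}.

By \eqref{eq:rep} and \eqref{eq:jump}, none of the eight subspaces
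$\sum_{u\in Q}A_u$ contains $A_v$. Choose $a_v\in A_v$ outside all eight. For
each cell, choose a linear form that vanishes on its subspace but not at $a_v$,
and let $F_v$ be the product of these eight forms. Doing this for every
$v\in R$, we obtain
\[ F_v(a_v)\ne0,\qquad F_v(a_u)=0\quad(u\in R\setminus\{v\}). \]
The polynomials $F_v$ are therefore linearly independent. They are homogeneous
of degree $8$ in $b$ variables, so $|R|\le b^8$.
\end{proof}

\subsubsection{Counting cuts}

Call a vertex set $U$ \emph{reduced} if every component of $\Gamma[U]$ and every
component of $\Gamma-U$ contains a terminal.

\begin{lemma}\label{lem:count}
We have $\sum_{U\text{ reduced}}e^{-48\,d(U)}\le2^k$.
\end{lemma}

\begin{proof}
We maintain a partition of the vertices into connected \emph{clusters}, starting
from singletons. A cluster is \emph{free} if it contains no terminal. In each
round, every free cluster $K$ picks an edge of $\delta(K)$ uniformly and
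independently, and clusters joined by picked edges are merged. Each free cluster
that results is a union of at least two previous free clusters. After $j$
rounds, every free cluster therefore has at least $2^j$ vertices. In particular,
the process ends with no free clusters.

Let $\mathcal E_U$ be the event that no edge of $\delta(U)$ is ever picked. On
this event, $U$ is the union of the final clusters that meet $U\cap T$. So the
events $\mathcal E_U$ for distinct sets $U$ with the same terminals are
disjoint, and $\sum_U\Pr[\mathcal E_U]\le2^k$. It remains to show that
$\Pr[\mathcal E_U]\ge e^{-48d(U)}$ when $U$ is reduced.

Condition on any history of $j\ge0$ rounds in which no edge of $\delta(U)$ was
picked. Then every cluster lies on one side of the cut. For a free cluster $K$,
put $a=|\delta(K)\cap\delta(U)|$ and $d=d(K)$. As $U$ is reduced, $K$ is not a
whole component of its side, so $a\le d-1$. Lemma \ref{lem:iso} gives
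$d\ge\max\{3,2^{j/8}\}$. By convexity of $a\mapsto-\ln(1-a/d)$ on $[0,d-1]$, and
since $\ln d\le(d-1)/\sqrt d$,
\[ -\ln\Big(1-\frac ad\Big)\ \le\ a\,\frac{\ln d}{d-1}\ \le\ \frac a{\sqrt d}
   \ \le\ a\,2^{-j/16}. \]
The numbers $a$ add up to at most $2d(U)$ over all free clusters. Hence the next
round avoids $\delta(U)$ with probability at least $\exp(-2d(U)\,2^{-j/16})$.
The lemma follows because $2\sum_{j\ge0}2^{-j/16}<48$.
\end{proof}

\subsubsection{Assembling the pieces}

\begin{proof}[Proof of Main Theorem \ref{main:minor}]
Let $\Gamma$ be the critical network given by Lemma \ref{lem:critical}.

(a) Suppose that $|S|<k/6$ and that no component of $\Gamma-D-S$ has more than
$2k/3$ terminals. Then some union $U$ of components has between $k/3$ and $2k/3$
terminals, and $\delta(U)\subseteq D\cup S$. Moving a terminal-free component of
$\Gamma[U]$ or of $\Gamma-U$ to the other side only removes edges from the cut.
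By repeating this we may assume that $U$ is reduced. Now \eqref{eq:wl} gives
$d(U)\ge k/3$, so at least half of $\delta(U)$ lies in $D$.

For a fixed $U$ with $d(U)\ge k/3$, this has probability at most
\[ 2^{d(U)}p^{d(U)/2}\ \le\ e^{-51d(U)}\ \le\ e^{-k}e^{-48d(U)}. \]
By Lemma \ref{lem:count}, the sum over all reduced sets is at most $(2/e)^k$.

(b) Let $\Gamma^\circ=\Gamma-T$. For a set $W$ of inner vertices, let
$d^\circ(W)$ be the size of its cut in $\Gamma^\circ$, and let $t(W)$ be the
number of terminals adjacent to it. For nonempty $W$, Lemma \ref{lem:iso} and
\eqref{eq:wl} give
\begin{equation}\label{eq:inner}
d^\circ(W)+t(W)\ge3,\qquad d^\circ(W)\ge\min\{t(W),\,k-t(W)\}.
\end{equation}
Applying this to a side with $t(W)\le k/2$ shows that $\Gamma^\circ$ is
$2$-edge-connected.

We claim that an inner edge $e$ lies in at most two cuts of $\Gamma^\circ$ of
size two. Its partners in such cuts are the bridges of $\Gamma^\circ-e$, and
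each of them separates the ends of $e$. If there are any, then deleting them
together with $e$ leaves pieces arranged in a cycle. Every proper union $W$ of
consecutive pieces has $d^\circ(W)=2$. By \eqref{eq:inner}, it has
$t(W)\in\{1,2\}$ or $t(W)\ge k-2$. If every piece had $t\le2$, some such union
would have $t\in\{3,4\}$, which is impossible. So one piece has $t\ge k-2$, and
there are at most two other pieces. This proves the claim.

Consequently $S$ has a subset $S'$ with $|S'|\ge|S|/3$, no two edges of which
form a cut of $\Gamma^\circ$. Let $\Gamma^\circ-S'$ have $c$ components. If
$c\ge2$, then at least three edges of $S'$ leave each component, so
$c\le2|S'|/3$. Put back $c-1$ edges of $S'$ to reconnect the graph. The
remaining edges form a set $I$ with $|I|\ge|S'|/3\ge|S|/9$.
\end{proof}

\section{Treewidth-based resolution lower bounds}\label{sec:res}

We now turn to the second question. Part (a) of the next theorem extends the
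bound of \cite{IRS} to unrestricted resolution. Part (b) is needed for a tight
result when the degrees are large.

\begin{maintheorem}\label{main:res}
There is an absolute constant $c>0$ such that every Tseitin formula
$\Ts(G,\sigma)$ satisfies the following.
\begin{enumerate}[(a)]
\item $\Res(G,\sigma)\ge2^{c\tw(G)}$.
\item If $3\Delta(G)\le\tw(L(G))+1$, then $\Res(G,\sigma)\ge2^{c\tw(L(G))}$.
\end{enumerate}
\end{maintheorem}

\subsection{Earlier bounds for unrestricted resolution}

The size--width relation of Ben-Sasson and Wigderson \cite{BSW} gives
$2^{\Omega(\tw(G)^2/|E|)}$ for bounded degree. This is tight on expanders, but
it is trivial once $|E|\ge\tw(G)^2$. Grids were handled by Dantchev and Riis
\cite{DR}. If every edge of the graph is doubled, then a random restriction
turns a width bound into a tight size bound \cite{bensasson}.

For arbitrary graphs, the best bound that we know of has the form
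$2^{\tw(G)^\lambda}$ with a constant $\lambda<1/2$. It comes from embedding a
grid, as in the work of Galesi, Itsykson, Riazanov and Sofronova \cite{GIRS},
and it uses the polynomial grid-minor theorem \cite{CCgrid}. That route cannot
go beyond $\lambda=1/2$ \cite{RST}. Our proof eliminates wide clauses by a
random restriction, in the manner of Beame and Pitassi \cite{BP}. Main Theorem
\ref{main:minor} supplies the redundancy that doubled edges would otherwise
provide.

\subsection{Low treewidth gives short refutations}

The upper bound that we match is the following.

\begin{theorem}[see \cite{rishdechter,AR}]\label{thm:upper}
Given a tree decomposition of $L(G)$ with bags of size at most $k$, variable
elimination produces a regular refutation of $\Ts(G,\sigma)$ of size at most
$|E|\,3^k$, in time $2^{O(k)}|E|^{O(1)}$.
\end{theorem}

\begin{cor}\label{cor:sim}
Let $\Ts(G,\sigma)$ have $M$ clauses, and let $k=\tw(L(G))+1$. Then
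\[ M+\Res(G,\sigma)=2^{\Theta(k+\log|E|)}. \]
Moreover, a regular refutation can be found in time
$(M+\Res(G,\sigma))^{O(1)}$. In particular, regular resolution polynomially
simulates resolution on Tseitin formulas.
\end{cor}

\begin{proof}
If $3\Delta(G)\le k$, apply Main Theorem \ref{main:res}(b). Otherwise
$M\ge2^{k/3-1}$. As $M\ge|E|$, the lower bound follows in both cases. The edges
at a vertex form a clique of $L(G)$, so $M\le|V|2^k$, and Theorem
\ref{thm:upper} gives the upper bound. For the algorithm, compute a tree
decomposition of $L(G)$ of width $O(k)$ in time $2^{O(k)}|E|^{O(1)}$
\cite{BDDFLP}, and apply Theorem \ref{thm:upper}.
\end{proof}

\subsection{Proof of Main Theorem \ref{main:res}}

We expand $G$ into a well-linked network and take the minor $\Gamma$ from Main
Theorem \ref{main:minor}. We then express the variables of the formula through
the inner edges of $\Gamma$, and fix a random $p$-fraction of these edges. If
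the refutation is short, only narrow clauses survive. The connectivity that
remains lets us trace a contradiction from the empty clause back to an axiom.

Put $H=G$ in case (a) and $H=L(G)$ in case (b), and let $k=\tw(H)+1$. We assume
$k\ge48$ until the last step.

\subsubsection{From graphs to networks}\label{sec:networks}

We start with a standard fact \cite{reed}, whose proof we include.

\begin{lemma}\label{lem:linked}
There is a set $X$ of $k$ vertices of $H$ such that any two disjoint subsets
$A,B\subseteq X$ of equal size are joined by $|A|$ vertex-disjoint paths.
\end{lemma}

\begin{proof}
By the duality theorem of Seymour and Thomas \cite{ST}, $H$ has a bramble of
order $k$. This is a family of connected sets, any two of which meet or are
adjacent, whose smallest hitting set $X$ has size $k$. Suppose that a set $Z$
with $|Z|<|A|$ separates $A$ from $B$. The members of the bramble that avoid $Z$
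all lie in one component of $H-Z$. This component misses $A$ or $B$, say $A$.
Then $(X\setminus A)\cup Z$ is a smaller hitting set, a contradiction. Menger's
theorem completes the proof.
\end{proof}

We build a network $N$ by replacing each vertex $v$ of $G$ with a graph $B_v$.
Each edge $uv$ of $G$ becomes an edge between $B_u$ and $B_v$, which we identify
with it. There is one terminal for each element of $X$.

\begin{enumerate}[(a)]
\item Here $B_v$ is a path on $\deg(v)+1$ vertices. The edges of $G$ at $v$ are
attached to the first $\deg(v)$ vertices, one to each. If $v\in X$, a terminal
is attached to the last vertex.
\item Here $B_v$ has a vertex $(v,e,e')$ for every ordered pair of edges $e,e'$
at $v$. For each $e$, the vertices $(v,e,\cdot)$ form a path that starts at
$(v,e,e)$. For $e\ne e'$, we join $(v,e,e')$ to $(v,e',e)$. An edge $e=uv$ of
$G$ joins $(u,e,e)$ to $(v,e,e)$. If $e\in X$, a terminal is attached to one of
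these two vertices.
\end{enumerate}

In both cases $N$ is subcubic and contains $H$ as a minor. In case (a) the
branch set of $v$ is $B_v$. In case (b) the branch set of $e=uv$ consists of the
paths $(u,e,\cdot)$ and $(v,e,\cdot)$. Each terminal is attached to the branch
set of its element of $X$. The paths of Lemma \ref{lem:linked} therefore lift to
disjoint paths between terminals, and $N$ is well-linked.

\subsubsection{Embedding the minor in the formula}

Let $\Gamma$ be the network that Main Theorem \ref{main:minor} gives for $N$,
and let $E^\circ$ be its set of inner edges. Each edge $f$ of $\Gamma$
corresponds to a path $P_f$ in $N$, and these paths are internally disjoint. For
an inner vertex $u$ of $\Gamma$, let $\nu(u)$ be the vertex of $G$ with
$u\in B_{\nu(u)}$.

Fix an inner vertex $u_0$ of $\Gamma$. Since $G$ is connected, there is an
assignment $z_0\in\F_2^E$ that violates the parity constraint at $\nu(u_0)$ and
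no other. For $y\in\F_2^{E^\circ}$ define $z(y)\in\F_2^E$ by
\[ z(y)_e=\begin{cases}
(z_0)_e+y_f&\text{if $e$ lies on $P_f$ with $f\in E^\circ$},\\
(z_0)_e&\text{if $e$ lies on no such path}.
\end{cases} \]
Thus, as in \cite{FMP}, one variable is copied along each path, and the edges
outside the minor are made irrelevant.

We say that $y$ \emph{points at} an inner vertex $u$ if
$\partial y=\{u_0\}+\{u\}$. For $f\in E^\circ$, the number of edges of $G$ at
$v$ that lie on $P_f$ has the same parity as the number of ends of $f$ in $B_v$.
Hence
\begin{equation}\label{eq:points}
\text{if $y$ points at $u$, then $z(y)$ violates only the constraint at
$\nu(u)$.}
\end{equation}

For a monomial $m$, let $S(m)$ be the set of $f\in E^\circ$ such that $P_f$
contains an edge whose variable occurs in $m$. For a clause $C$, put
$S(C)=S(m_C)$. The value $m(z(y))$ depends only on the coordinates of $y$ in
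$S(m)$, and the equation $m(z(y))=1$ determines all of these coordinates.

\subsubsection{The random restriction}

Choose $D\subseteq E^\circ$ as in Main Theorem \ref{main:minor}(a), and call it
\emph{good} if the conclusion stated there holds. Suppose that $D$ is good. For
$S\subseteq E^\circ$ with $|S|<k/6$, let $\Core(S)$ be the set of inner vertices
in the unique component of $\Gamma-D-S$ with more than $2k/3$ terminals. It is
nonempty, and it can only shrink as $S$ grows.

Pick $u^*\in\Core(\emptyset)$ if $D$ is good, and put $u^*=u_0$ otherwise. Let
$y^*$ be uniformly random among the vectors that point at $u^*$, and define
\[ \Y=\{y\in\F_2^{E^\circ}: y_f=y^*_f\text{ for all }f\in D\}. \]
A monomial $m$ is \emph{live} if $m(z(y))=1$ for some $y\in\Y$.

\begin{lemma}\label{lem:restrict}
Given fewer than $\frac12e^{pk/432}$ monomials, there is an outcome of $(D,y^*)$
in which $D$ is good and every live monomial $m$ among them has $|S(m)|<k/24$.
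\end{lemma}

\begin{proof}
Let $|S(m)|\ge k/24$. By Main Theorem \ref{main:minor}(b), there is
$I\subseteq S(m)$ with $|I|\ge k/216$ such that $\Gamma-I$ is connected. Each
$f\in I$ lies on a cycle that contains no other edge of $I$, and adding a cycle
to $y^*$ does not change the vertex at which it points. So, given $D$, the
restriction of $y^*$ to $I$ is uniform. For $m$ to be live, $y^*$ must take
prescribed values on $I\cap D$. Therefore
\[ \Pr[m\text{ is live}]\ \le\ \mathbb E\,2^{-|I\cap D|}\ =\ (1-p/2)^{|I|}
   \ \le\ e^{-pk/432}. \]
The set $D$ fails to be good with probability at most $(2/e)^k<1/2$. A union
bound finishes the proof.
\end{proof}

From now on $D$ is good. We can move the violated constraint freely within the
core. Indeed, adding a path of $\Gamma-D-S$ to $y$ shows the following.
\begin{enumerate}
\item[($*$)] If $y\in\Y$ points at a vertex of $\Core(S)$, then for every
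$u\in\Core(S)$ some $y'\in\Y$ points at $u$ and agrees with $y$ on $S$.
\end{enumerate}

\begin{lemma}\label{lem:axiom}
Let $C$ be an axiom, and let $S\supseteq S(C)$ satisfy $|S|+1<k/6$. If $y\in\Y$
points at a vertex of $\Core(S)$, then $z(y)$ satisfies $C$.
\end{lemma}

\begin{proof}
Suppose that $C$ is an axiom at $v$ and that $z(y)$ falsifies it. By ($*$) and
\eqref{eq:points}, every $u\in\Core(S)$ has $\nu(u)=v$. That is,
$\Core(S)\subseteq B_v$. We treat the two constructions separately.

(a) Let $f$ be an edge of $\Gamma-D-S$ with both ends in $\Core(S)$. Since
$f\notin S(C)$, the path $P_f$ contains no edge of $G$ at $v$, so it stays
inside $B_v$. As $B_v$ is a path, $\Core(S)$ induces a path in $\Gamma-D-S$.
Take the shortest initial segment of this path that is adjacent to at least
$k/3$ terminals. It is adjacent to fewer than $k/3+3\le2k/3$ terminals, so it is
not the whole path. Let $f$ be the next edge. Then no component of
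$\Gamma-D-S-f$ has more than $2k/3$ terminals. This contradicts the fact that
$D$ is good.

(b) More than $2k/3$ terminals are adjacent in $\Gamma$ to $\Core(S)$, and they
are joined to $B_v$ by edge-disjoint paths of $N$. But at most $2\deg(v)$ edges
of $N$ leave $B_v$, and $2\deg(v)\le2k/3$ by the hypothesis of case (b). This is
again a contradiction.
\end{proof}

\subsubsection{Tracing the refutation}

\begin{proof}[Proof of Main Theorem \ref{main:res}]
Suppose that a refutation has fewer than $\frac12e^{pk/432}$ clauses. Apply
Lemma \ref{lem:restrict} to their monomials $m_C$. Every clause of the
refutation that is falsified by $z(y)$ for some $y\in\Y$ then has
$|S(C)|<k/24$. Call such a clause \emph{reached} if $y$ can be chosen to point
at a vertex of $\Core(S(C))$. The empty clause is reached, by $y^*$.

Let a reached clause $C$ be obtained by resolving on $x_e$, and put
$S'=S(C)\cup S(x_e)$. Then $|S'|<k/24+1<k/6$, and
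$\Core(S')\subseteq\Core(S(C))$. By ($*$), some $y'\in\Y$ points at a vertex of
$\Core(S')$ while $z(y')$ still falsifies $C$. This assignment falsifies one of
the two premises, say $C'$. Since $S(C')\subseteq S'$, we have
$\Core(S')\subseteq\Core(S(C'))$, so $C'$ is reached.

Continuing in this way we arrive at a reached axiom, which contradicts Lemma
\ref{lem:axiom}. Hence $\Res(G,\sigma)\ge\frac12e^{pk/432}$ whenever $k\ge48$.
Since $\Res(G,\sigma)\ge2$ always holds, we get $\Res(G,\sigma)\ge2^{pk/864}$
for every $k$. So we may take $c=p/864$.
\end{proof}

\section{Related Results}\label{sec:related}

Lemmas \ref{lem:restrict} and \ref{lem:axiom} do not refer to the resolution
rule. We use them here to show that algebraic and semidefinite reasoning cannot
beat treewidth either.

\subsection{Algebraic and semidefinite refutations}

In the next two definitions, equations are between functions on $\{0,1\}^E$.
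Reasoning modulo the Boolean axioms is thus free of charge, which only
strengthens the lower bounds.

\begin{Def}
A \emph{sum-of-squares refutation} is an identity
\[ -1=\sum_i a_i\,m_i\,m_{C_i}+\sum_j q_j^2, \]
where the $a_i$ are real, the $m_i$ are monomials, the $C_i$ are axioms, and the
$q_j$ are real linear combinations of monomials. Its \emph{size} is the number
of distinct monomials among the products $m_im_{C_i}$ and the terms of the
$q_j$. \emph{Sherali--Adams} is the case in which each $q_j$ has a single term.
\end{Def}

\begin{Def}
A \emph{polynomial calculus refutation} over a field is a sequence of linear
combinations of monomials that ends with $1$. Each line is $m_C$ for an axiom
$C$, or equals a linear combination of two earlier lines, or equals an earlier
line times a literal. Its \emph{size} is the number of distinct monomials that
appear.
\end{Def}

\subsection{The lower bound}

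We combine our restriction with the standard functional for parity constraints
\cite{BGIP,grigoriev}. Its use for both systems at once follows Berkholz
\cite{berkholz}.

\begin{theorem}
Let $k=\tw(G)+1$, or let $k=\tw(L(G))+1$ and assume $3\Delta(G)\le k$. If
$k\ge48$, then every sum-of-squares refutation of $\Ts(G,\sigma)$ has size at
least $\frac12e^{pk/432}$. The same holds for polynomial calculus over every
field of characteristic different from $2$.
\end{theorem}

\begin{proof}
Suppose that a smaller refutation exists, and apply Lemma \ref{lem:restrict} to
its monomials. Put $w=k/24$, so that $3w+1<k/6$. Through $y\mapsto z(y)$ we
regard every polynomial as a function on $\Y$. The characters
\[ \chi_S(y)=(-1)^{\sum_{f\in S}y_f},\qquad S\subseteq E^\circ\setminus D, \]
form a basis of these functions. Each monomial of the refutation either vanishes
on $\Y$ or is a combination of characters with $|S|<w$.

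For $u\in\Core(\emptyset)$, the vectors in $\Y$ that point at $u$ form a coset
$\Y_u$ of the cycle space of $\Gamma-D$. For $|S|<k/6$, let $\Lambda(\chi_S)$ be
the average of $\chi_S$ over $\Y_u$, where $u\in\Core(S)$. This does not depend
on $u$, since any two of these cosets differ by a path that avoids $S$. Extend
$\Lambda$ linearly. If a function depends only on the coordinates in a set $S$
with $|S|<k/6$, then $\Lambda$ is its average over $\Y_u$ for any
$u\in\Core(S)$. In particular $\Lambda(1)=1$. By Lemma \ref{lem:axiom},
\begin{equation}\label{eq:vanish}
\Lambda(g\,m_C)=0
\end{equation}
whenever $C$ is an axiom and $g$ depends only on a set $S\supseteq S(C)$ with
$|S|<2w$.

Write $S\sim S'$ if $\chi_S\chi_{S'}$ is constant on the cosets of the cycle
space. This is an equivalence relation. Let $|S\cup S'\cup S''|<k/6$, and
average over $\Y_u$ with $u\in\Core(S\cup S'\cup S'')$. If $S\not\sim S'$, we
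get $\Lambda(\chi_S\chi_{S'})=0$. If $S\sim S'$, we get
$\Lambda(\chi_S\chi_{S'})=\pm1$ and
\begin{equation}\label{eq:mult}
\Lambda(\chi_{S''}\chi_{S'})=\Lambda(\chi_{S''}\chi_S)\,\Lambda(\chi_S\chi_{S'}).
\end{equation}

\emph{Sum-of-squares.} Consider the matrix $(\Lambda(\chi_S\chi_{S'}))$ indexed
by sets of size less than $w$. It is block diagonal, with one block for each
class. By \eqref{eq:mult}, a block with representative $S_0$ equals $vv^T$,
where $v_S=\Lambda(\chi_S\chi_{S_0})$. Hence $\Lambda(q_j^2)\ge0$ for all $j$.
Each product $m_im_{C_i}$ either vanishes on $\Y$ or is covered by
\eqref{eq:vanish}. Applying $\Lambda$ to the refutation gives $-1\ge0$.

\emph{Polynomial calculus.} We show by induction that every line $g$ satisfies
$\Lambda(g\chi_S)=0$ for all $|S|<w$. An axiom either vanishes on $\Y$ or is
covered by \eqref{eq:vanish}, and linear combinations preserve the property. On
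$\Y$, a literal is a constant or has the form $(1\pm\chi_{\{f\}})/2$. So for a
multiplication step it is enough to show that $\Lambda(g\chi_{S'})=0$ for
$|S'|<w+1$. This is clear if no character occurring in $g$ is equivalent to
$S'$. Otherwise $S'\sim S$ for some $|S|<w$, and \eqref{eq:mult} gives
$\Lambda(g\chi_{S'})=\pm\Lambda(g\chi_S)=0$. The last line now yields
$\Lambda(1)=0$, a contradiction.
\end{proof}

All these systems simulate resolution with polynomial overhead in size (see,
e.g., \cite{ALN}). The argument of Corollary \ref{cor:sim} therefore shows that
their minimum refutation sizes on Tseitin formulas, with the size of the formula
included, are all polynomially related to that of regular resolution.

\end{document}
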